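\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,bm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cH{{\mathcal H}}
\newcommand\bE{{\mathbf E}}
\newcommand\bP{{\mathbf P}}
\newcommand\be{{\mathbf e}}
\newcommand\ve{{\varepsilon}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Hydrodynamics of the Frenkel--Kontorova chain]
{Hydrodynamic limit and Green--Kubo mobility for the underdamped
Frenkel--Kontorova chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

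\begin{abstract}
We consider a chain of oscillators in a periodic substrate potential, with
Langevin thermostats acting on the velocities. We prove that in the diffusive
scaling the stretch follows a non-linear diffusion equation whose mobility is
given by the Green--Kubo formula. The result holds for every friction, every
positive temperature and every strength of the substrate. The system is
non-gradient and its noise is degenerate, so the usual sector condition is not
available. We replace it with a hypocoercive bound, uniform in the size of the
system. The closed forms are characterized without a spectral gap for the
canonical measures.
\end{abstract}
\maketitle

\section{Introduction}

The Frenkel--Kontorova chain is a line of particles joined by springs and lying
in a periodic potential $W$. It is the standard model for dislocations, adsorbed
layers, charge density waves and sliding friction \cite{BK}. At zero temperature
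the substrate can pin the chain. At positive temperature the chain is expected to
creep, with a local velocity proportional to the gradient of the tension. This is
the law proposed by Spohn \cite{S} for rough interfaces. The constant of
proportionality, the \emph{mobility}, should be the time integral of an
equilibrium velocity correlation. In this article we derive this law from
Newton's equations with Langevin thermostats.

When $W=0$ the system is \emph{gradient}: up to a time derivative and a
martingale, the velocity of a particle is the difference of the tensions of two
springs. For such systems the entropy method of \cite{GPV} and its variants give
the hydrodynamic limit, both without inertia \cite{GPV,FS} and with inertia
\cite{OV,T,LO}. The substrate destroys this structure. The force $W'(q_x)$ is of
order one and is not a difference, and its average has to be computed to order
$1/N$, where $N$ is the number of particles.

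Non-gradient systems are treated by the method of Varadhan \cite{V} and Quastel
\cite{Q}. See \cite[Chapter 7]{KL} for an exposition, \cite{VY} for mixing Gibbs
measures and \cite{FGW} for a quantitative theory. The method extends to
non-reversible dynamics when the antisymmetric part of the generator is dominated
by the Dirichlet form of the noise (the \emph{sector condition}, see \cite{Ko}).
This fails when the noise acts only on the velocities, since the Dirichlet form
then vanishes on every function of the positions. The closest result for
anharmonic chains is due to Olla and Sasada \cite{OS}. It concerns equilibrium
fluctuations, with a noise that also moves the positions. We know of no earlier
non-linear hydrodynamic limit in the literature for a non-gradient anharmonic
chain with noise on the velocities only.

The proof has three ingredients. The first is that the entropy production
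controls the Fisher information in the positions as well as in the velocities,
uniformly in $N$. Hypocoercive bounds (cf.\ \cite{Vi}) of this kind were
introduced in hydrodynamic limits by Letizia and Olla \cite{LO}, who used them to
obtain the two blocks estimate for a gradient chain. Here they replace the sector
condition. The Liouville operator is a \emph{bounded} bilinear form in the full
gradient. We can therefore take a weak limit of $N\nabla\log f$, where $f$ is the
density of the system, in the spirit of two-scale convergence \cite{BMW}, and
identify the limit by an energy identity.

The second ingredient deals with the fact that the Gibbs measures are not
product. We construct local functions that measure the tension, and whose
discrete gradient is exactly the divergence of a bounded local vector field. They
come from inserting a particle at an integer distance from its neighbour, which
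is a version of Widom's insertion \cite{W}.

The third is the characterization of closed forms. We follow the outline of
\cite{V}, but we use neither a canonical spectral gap nor a local limit theorem.
Instead we store the excess length of a block in a dilute family of kinks outside
the block.

The article is organized as follows. Section \ref{sec:model} defines the dynamics
and states the results. Section \ref{sec:bounds} contains the bounds on the Fisher
information. In Section \ref{sec:response} we solve the linear response problem
and prove the Green--Kubo formula. In Section \ref{sec:limit} we identify the
limit points. The four appendices contain the classification of the Gibbs
measures, a variance inequality, the theorem on closed forms and the uniqueness
for the limit equation.

\section{The dynamics and the results}\label{sec:model}

Let $V,W$ be smooth functions on $\R$. We assume that
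\begin{enumerate}[i)]
\item $W$ has period $1$;
\item $V=V_0+V_1$, where $0<c\le V_0''\le C$ and $V_1$ is bounded;
\item the derivatives of $V$ of order at least two are bounded.
\end{enumerate}
The classical model is $V(r)=\frac k2(r-a)^2$, $W(q)=A\cos 2\pi q$. We set the
mass and the temperature equal to one. This is no restriction, since $V$, $W$ and
the friction $\gamma>0$ are arbitrary.

We consider $N$ particles on a ring: $q_{x+N}=q_x+M_N$ and $p_{x+N}=p_x$, where
$M_N$ is an integer with $|M_N|\le CN$. With $r_x=q_x-q_{x-1}$, the Hamiltonian is
\[
\cH=\sum_x\Big(\frac{p_x^2}2+V(r_x)+W(q_x)\Big),
\]
and the equations of motion are
\begin{equation}\label{eq:sde}
\begin{cases}
dq_x=p_x\,dt,\\
dp_x=\big(V'(r_{x+1})-V'(r_x)-W'(q_x)-\gamma p_x\big)dt+\sqrt{2\gamma}\,dw_x ,
\end{cases}
\end{equation}
with independent Wiener processes $w_1,\dots,w_N$. We identify two configurations
if they differ by the addition of one integer to all the positions. On the
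quotient, the probability $\nu^N\propto e^{-\cH}dq\,dp$ is invariant.

The letter $\alpha$ denotes any of the coordinates $q_x,p_x$, and
$\partial_\alpha^*=\partial_\alpha\cH-\partial_\alpha$. We write $z_x=(q_x,p_x)$
and $\nabla_x=(\partial_{q_x},\partial_{p_x})$. The generator is
\begin{equation}\label{eq:gen}
L=\sum_x\big(\partial_{p_x}^*\partial_{q_x}-\partial_{q_x}^*\partial_{p_x}
-\gamma\,\partial_{p_x}^*\partial_{p_x}\big).
\end{equation}
Its adjoint $L^*$ is obtained by reversing the velocities.

\subsection{Gibbs measures}
Let $\Omega=(\R^2)^\Z/\Z$ be the space of infinite configurations, with the same
identification. Let $S_x$ be the shift, $(S_x\omega)_y=\omega_{x+y}$. We call
$\theta_x=q_x \bmod 1\in\T$ the \emph{phase} of the particle $x$. We denote by
$\cC$ the smooth local functions on $\Omega$ that are bounded together with their
derivatives.

For a tension $\tau\in\R$, the operator
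$g\mapsto\int e^{\tau r-V(r)-W(\theta+r)}g(\theta+r)\,dr$ has a continuous
positive kernel on $\T$. Let $\Lambda(\tau)$ and $g_\tau>0$ be its principal
eigenvalue and eigenfunction. Under the Gibbs measure $\nu_\tau$ on $\Omega$, the
$p_x$ are independent standard Gaussians. The positions are independent of them
and form the stationary Markov chain in which $r_{x+1}$, given $\theta_x=\theta$,
has density
\begin{equation}\label{eq:chain}
\Lambda(\tau)^{-1}\,e^{\tau r-V(r)-W(\theta+r)}\,g_\tau(\theta+r)/g_\tau(\theta).
\end{equation}
We write $E_\tau$ for the expectation. We use the following standard consequences
of the Perron--Frobenius theorem.

The chain read from right to left has the same form. The phase $\theta_0$ has a
continuous positive density, and the law of $\theta_k$ given $\theta_0$ has
density $1+O(e^{-ck})$ with respect to it. Given all the phases, the $r_x$ are
independent, with weights $e^{\tau r-V(r)}$ on $\theta_x-\theta_{x-1}+\Z$. The
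adjoint of $\partial_\alpha$ in $L^2(\nu_\tau)$ is $\partial^*_\alpha$.

The function $\log\Lambda$ is smooth, and $R(\tau):=E_\tau[r_0]=(\log\Lambda)'(\tau)$.
The derivative $R'$ is the asymptotic variance of $q_n-q_0$, which is positive, as
one sees by conditioning on the phases. Moreover
\begin{equation}\label{eq:Lambda}
C^{-1}\le \Lambda(\tau)\,\exp\Big(-\max_r\,(\tau r-V_0(r))\Big)\le C .
\end{equation}
Hence $\log\Lambda(\tau)\ge c\tau^2-C$, and $R$ has a smooth increasing inverse
$\bm\tau:\R\to\R$ with $|\bm\tau(\rho)|\le C(1+|\rho|)$.

\subsection{The mobility}
Start from $\nu_\tau$, let the particles $1,\dots,n$ evolve by \eqref{eq:sde}, and
keep the others fixed. With $\mathfrak p=p_1+\dots+p_n$, define
\[
\mu_{n,\lambda}(\tau)=\frac1n\int_0^\infty e^{-\lambda t}\,
\mathbb E\big[\mathfrak p(t)\,\mathfrak p(0)\big]\,dt .
\]

\begin{thm}\label{thm:GK}
For every $\tau$, $\mu_{n,\lambda}(\tau)$ converges to a limit $\mu(\tau)$ as
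$\lambda\to0$ and $\lambda n\to\infty$. The function $\mu$ is continuous, and
\[
0<c\le\mu(\tau)\le\gamma^{-1}
\]
with $c$ independent of $\tau$. The last inequality is strict unless $W$ is
constant.
\end{thm}

\subsection{The hydrodynamic limit}
The macroscopic equation, on the torus $\T$, is
\begin{equation}\label{eq:hydro}
\partial_t\rho=\partial_u\big(\mu(\bm\tau(\rho))\,\partial_u\bm\tau(\rho)\big)
=\partial_u^2\Phi(\rho),\qquad \Phi(\rho)=\int_0^{\bm\tau(\rho)}\mu(s)\,ds .
\end{equation}
A weak solution is a measurable family $(\rho_t)_{t\ge0}$, bounded in $L^2(\T)$,
such that for all smooth $G$ and all $t$
\[
\int G\,(\rho_t-\rho_0)\,du=\int_0^t\!\!\int G''\,\Phi(\rho_s)\,du\,ds .
\]

Let $f_t$ be the density of the system at time $t$ with respect to $\nu^N$, and
$H(f)=\int f\log f\,d\nu^N$. The empirical stretch at the macroscopic time $t$ is
\[
\pi^N_t=\frac1N\sum_{x=1}^Nr_x(N^2t)\,\delta_{x/N}.
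\]

\begin{thm}\label{thm:main}
Assume that $H(f_0)\le CN$, and that $\langle\pi_0^N,G\rangle\to\int G\rho_0\,du$
in probability for every smooth $G$, where $\rho_0\in L^2(\T)$. Then
\eqref{eq:hydro} has a unique weak solution starting from $\rho_0$, and for all
$t\ge0$ and $G\in C(\T)$
\[
\lim_{N\to\infty}\mathbb E\Big|\langle\pi_t^N,G\rangle-\int G\rho_t\,du\Big|=0 .
\]
\end{thm}

The proof also gives local equilibrium.

\begin{cor}\label{cor:loc}
For $\varphi\in\cC$ and $G\in C(\T)$,
\[
\lim_{N\to\infty}\int_0^T\mathbb E\Big|\frac1N\sum_xG\big(\tfrac xN\big)
\varphi\big(S_xz(N^2t)\big)
-\int G(u)\,E_{\bm\tau(\rho_t(u))}[\varphi]\,du\Big|\,dt=0 .
\]
\end{cor}

\section{Entropy and hypocoercive bounds}\label{sec:bounds}

Let $I(f)=\sum_x\int|\nabla_xf|^2f^{-1}d\nu^N$ be the Fisher information in all
the variables. For $t>0$ the density $f_t$ is smooth, by H\"ormander's theorem.

\begin{prop}\label{prop:fisher}
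If $H(f_0)\le CN$, then, with $C$ independent of $N$,
\begin{equation}\label{eq:apriori}
\sup_t\int\frac1N\sum_x(r_x^2+p_x^2)\,f_t\,d\nu^N\le C,
\qquad\int_1^\infty I(f_t)\,dt\le CN .
\end{equation}
\end{prop}

A bound of this type was obtained in \cite{LO} by differentiating a twisted Fisher
information. We use the coupling of Guillin and Wang \cite{GW}, which needs no
regularity of $f_0$.

\begin{proof}
The partition function of $\nu^N$ is at least $e^{-CN}$, as one sees by
restricting to $|q_x-xM_N/N|\le\frac12$. Since $V(r)\ge cr^2-C$, it follows that
$\int\exp(\delta\sum_x(r_x^2+p_x^2))\,d\nu^N\le e^{CN}$ for small $\delta$. The
first bound follows from the entropy inequality and $H(f_t)\le H(f_0)$.

Let $P_t=e^{tL}$. Fix an initial point $z$ and a vector $v\in\R^{2N}$. Let
$h:[0,1]\to\R^N$ be the cubic with $(h,h')(0)=v$ and $(h,h')(1)=0$. The process
$z(s)+\ve(h(s),h'(s))$ starts from $z+\ve v$ and ends at $z(1)$. It solves
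\eqref{eq:sde} with the additional force
\[
\ve(h''+\gamma h')+\partial_q\cH(q+\ve h)-\partial_q\cH(q).
\]
The Euclidean norm of this force is at most $C\ve|v|$, because
$\|\partial_q^2\cH\|\le4\|V''\|_\infty+\|W''\|_\infty$. Differentiating Girsanov's
formula at $\ve=0$ gives, for bounded $F$,
\[
\partial_vP_1F(z)=\mathbb E_z\big[F(z(1))\,M\big],
\]
where $M$ is a stochastic integral with quadratic variation at most $C|v|^2$. In
particular $\mathbb E_ze^{sM}\le e^{Cs^2|v|^2}$ for all $s$. The Schwarz inequality,
and for $F\geq0$ the entropy inequality optimized in $s$, give
\begin{equation}\label{eq:bismut}
|\nabla P_1F|^2\le CP_1F^2,\qquad
\frac{|\nabla P_1F|^2}{P_1F}\le C\big(P_1(F\log F)-P_1F\log P_1F\big).
\end{equation}
The constants do not depend on $N$, and the same bounds hold for $P_1^*$.
Integrating the second one we get
\[
I(f_{t+1})\le C\big(H(f_t)-H(f_{t+1})\big).
\]
Unbounded densities are reached by truncation, since $I$ and $H$ are lower
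semicontinuous. The integral of the right hand side over $t\ge0$ is at most
$CH(f_0)$.
\end{proof}

\section{Linear response}\label{sec:response}

In this section $\|\cdot\|$ is the norm of $L^2(\nu_\tau)$, and the constants do
not depend on $\tau$.

\subsection{Local functions that measure the tension}
For $j\in\Z$ let
\begin{equation}\label{eq:m}
m_j(\tau)=e^{j\tau-V(j)}/\Lambda(\tau),\qquad\text{so that}\qquad
m_j'=(j-R)\,m_j .
\end{equation}

\begin{lem}\label{lem:gauge}
For each $j\in\Z$ there are functions $\psi,b,\beta$ of $(q_{-1},q_0,q_1)$ on
$\Omega$, continuous outside $\{r_0=j\}\cup\{r_1=j\}$, with the following
properties. The function $\beta$ is bounded, $b$ is bounded uniformly in $j$, and
$\psi$ has at most linear growth. Writing $\psi_x=\psi\circ S_x$, and similarly
for $b$ and $\beta$, we have in the sense of distributions
\begin{equation}\label{eq:gauge}
\psi_{x+1}-\psi_x=\partial_{q_x}^*(b_x+\beta_x)-\partial^*_{q_{x+1}}\beta_{x+1}.
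\end{equation}
For all $\tau$ and all $\varphi\in\cC$,
\begin{equation}\label{eq:means}
E_\tau[\psi]=m_j(\tau),\qquad E_\tau[b]=-m_j'(\tau),\qquad
\sum_xE_\tau[b_x\,\partial_{q_x}\varphi]=0 .
\end{equation}
\end{lem}

\begin{proof}
Let $s_x=r_x-j$, let $Y=\mathbf 1_{(0,\infty)}$, and set
\[
b_x=e^{W(q_x)+V(r_x)+V(r_{x+1})-V(r_x+r_{x+1}-j)-V(j)}\,
\big(Y(s_x)+Y(s_{x+1})-1\big).
\]
The last factor vanishes unless $s_x$ and $s_{x+1}$ have the same sign. In that
case $V_0(r_x)+V_0(r_{x+1})\le V_0(r_x+r_{x+1}-j)+V_0(j)$ by convexity. So $b$ is
bounded uniformly in $j$.

The product of $e^{-\cH}$ and the exponential in $b_x$ does not depend on $q_x$.
Since $W(q_x)=W(q_{x+1})$ when $s_{x+1}=0$, we obtain
\begin{equation}\label{eq:Delta}
\partial^*_{q_x}b_x=\Delta_{x+1}-\Delta_x,\qquad \Delta_x=e^{W(q_x)}\delta(s_x).
\end{equation}
Let $\kappa$ be a smooth function equal to $Y$ outside $[-1,1]$, and set
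\begin{align*}
\beta_x&=e^{W(q_x)}(\kappa-Y)(s_x),\\
\psi_x&=e^{W(q_x)}\kappa'(s_x)-\big(V'(r_x)-V'(r_{x+1})\big)\beta_x .
\end{align*}
Then $\Delta_x=\psi_x+\partial_{q_x}^*\beta_x$, which gives \eqref{eq:gauge}.

By \eqref{eq:chain}, the conditional expectation of $\Delta_x$ given the particles
on the left of $x$ is the constant $m_j(\tau)$. Moreover $\theta_x=\theta_{x-1}$
on the support of $\Delta_x$. Hence $E_\tau[\psi]=m_j$, and
$E_\tau[\varphi\Delta_x]=m_jE_\tau[\varphi]$ when $x$ is far from the sites of
$\varphi$, on either side. Summing \eqref{eq:Delta} against $\varphi$ gives the
last identity in \eqref{eq:means}.

To compute $E_\tau[b]$, integrate first in $q_0$. The integral of
$Y(s_0)+Y(s_1)-1$ is $r-j$, where $r=r_0+r_1-j$. The remaining weight of $r$ is
$m_j$ times the density \eqref{eq:chain}. So $E_\tau[b]=(R-j)m_j$.
\end{proof}

\subsection{Closed and harmonic forms}
A \emph{form} is a pair $\xi=(\xi^q,\xi^p)\in L^2(\nu_\tau)^2$. Its components are
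$\xi_{q_x}=\xi^q\circ S_x$ and $\xi_{p_x}=\xi^p\circ S_x$. It is \emph{closed} if
\begin{equation}\label{eq:closed}
E_\tau[\xi_\alpha\,\partial^*_{\alpha'}\varphi]
=E_\tau[\xi_{\alpha'}\,\partial^*_{\alpha}\varphi]
\end{equation}
for all $\alpha,\alpha'$, and all $\varphi\in\cC$ whose support is bounded in the
variables $r_x,r_{x+1},p_x$ of the sites $x$ of $\alpha$ and $\alpha'$. By Fubini's
theorem this means that, for almost every configuration outside a finite
interval, the components of $\xi$ in the interval form a weak gradient.

Examples are the constant form $\be=(-1,0)$ and
$d\varphi=\sum_x\nabla_0(\varphi\circ S_x)$ for $\varphi\in\cC$. Let $\cE$ be the
closure of $\{d\varphi:\varphi\in\cC\}$. It contains $d\varphi$ for every local
$\varphi\in H^1(\nu_\tau)$. In Appendix C we prove the following.

\begin{prop}\label{prop:closed}
Every closed form belongs to $\R\be+\cE$.
\end{prop}

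If $\xi\in c\,\be+\cE$, then \eqref{eq:means} gives, for every $j$,
\begin{equation}\label{eq:class}
E_\tau[\xi^q\,b]=c\,m_j'(\tau).
\end{equation}
By \eqref{eq:Lambda}, $m_j(\tau)$ is bounded below for the two consecutive integers
$j$ that surround the maximizer of $\tau r-V_0(r)$. One of them satisfies
$|j-R(\tau)|\ge\frac12$. So $c=c(\xi)$ is unique, and
\begin{equation}\label{eq:classbound}
|c(\xi)|\le C\|\xi^q\| .
\end{equation}
We call $c(\xi)$ the \emph{class} of $\xi$.

The generator \eqref{eq:gen} corresponds to the bounded bilinear form
\[
\cB(\xi,\zeta)=E_\tau\big[\gamma\,\xi^p\zeta^p+\xi^q\zeta^p-\xi^p\zeta^q\big].
\]
A closed form $\xi$ is \emph{harmonic} if $\cB(\xi,d\varphi)=0$ for all
$\varphi\in\cC$. By continuity, $\cB(\xi,\cdot)$ then vanishes on $\cE$.

\begin{prop}\label{prop:cell}
There is a unique harmonic form $\xi^\tau$ of class one, and every harmonic form
equals $c(\xi)\,\xi^\tau$. The limit in Theorem \ref{thm:GK} exists and is the
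mean of the $p$-component of $\xi^\tau$. In particular, every harmonic form
satisfies
\begin{equation}\label{eq:ohm}
E_\tau[\xi^p]=\mu(\tau)\,c(\xi).
\end{equation}
\end{prop}

\begin{proof}
\emph{Uniqueness.} Let $\xi$ be harmonic of class zero. Then $\xi\in\cE$, so
$\gamma\|\xi^p\|^2=\cB(\xi,\xi)=0$. By \eqref{eq:closed}, $\xi^q$ depends on none
of the $p_x$, so it is a function of the positions. Take
$\varphi=a\arctan p_0$, where $a\in\cC$ depends only on the positions. Then
$\cB(\xi,d\varphi)=0$ reads $E_\tau[\xi^qa]=0$. Hence $\xi=0$.

\emph{Existence.} Let $L$ now be the generator of the particles $1,\dots,n$, and
\[
v=\int_0^\infty e^{-\lambda t}P_t^*\mathfrak p\,dt,\qquad\text{so that}\qquad
(\lambda-L^*)v=\mathfrak p .
\]
The functions $P_t^*\mathfrak p$ are smooth, with derivatives of polynomial growth.
The first bound in \eqref{eq:bismut} holds also for this dynamics, so the integral
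converges in $H^1$ of the variables $z_1,\dots,z_n$. The next two estimates are
justified by stopping the integral at a finite time and passing to the limit.

Multiplying the equation by $v$ gives
\[
\lambda\|v\|^2+\gamma\|\partial_pv\|^2=n\mu_{n,\lambda}
=\sum_xE_\tau[\partial_{p_x}v]\le\sqrt n\,\|\partial_pv\| .
\]
So $\mu_{n,\lambda}\le\gamma^{-1}$. To bound $\partial_qv$ we use the vector fields
$Z_x=\partial_{p_x}+\partial_{q_x}$ of \cite{LO}; see \cite{PV} for the corrector
problem of a single particle. We have
$[\partial_p,L^*]=-\partial_q-\gamma\partial_p$ and
$[\partial_q,L^*]=(\partial_q^2\cH)\partial_p$. With $\mathbf 1=(1,\dots,1)$ it
follows that
\[
(\lambda+1-L^*)(Zv-\mathbf 1)
=(1-\gamma+\partial_q^2\cH)\,\partial_pv-\lambda\mathbf 1 .
\]
Multiply by $Zv-\mathbf 1$ and use that $-L^*$ is a nonnegative form. We obtain
\begin{equation}\label{eq:qbound}
\frac1n\|\partial_qv-\mathbf 1\|^2\le C(\mu_{n,\lambda}+\lambda^2).
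\end{equation}

The forms $\zeta^{n}=n^{-1}\sum_{x=1}^n(\nabla_xv)\circ S_{-x}$ are therefore
bounded. Let $\zeta$ be a weak limit point as $\lambda\to0$, $\lambda n\to\infty$.
The form $\zeta^n$ satisfies \eqref{eq:closed} up to a bounded number of boundary
terms, each $O(n^{-1/2})$. So $\zeta$ is closed. Summing \eqref{eq:gauge} against
$v$,
\[
E_\tau[(\zeta^n)^q\,b]=\frac1nE_\tau[v(\psi_n-\psi_1)]+O(n^{-1/2})
=O\big((\lambda n)^{-1/2}\big),
\]
so $\zeta$ has class zero.

Next we test the equation for $v$ with the sum of those translates of
$\varphi\in\cC$ whose sites lie in $[1,n]$. This sum has variance $O(n)$, and $v$
has mean zero. So the term containing $\lambda v$ is $O(\sqrt\lambda\,n)$. Dividing
by $n$ we get in the limit
\[
\cB(\zeta,d\varphi)=\sum_xE_\tau[\partial_{p_x}\varphi]=-\cB(\be,d\varphi).
\]
Thus $\xi^\tau=\be+\zeta$ is harmonic of class one. By uniqueness, $\zeta$ does not
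depend on the subsequence. Hence
$\mu_{n,\lambda}=E_\tau[(\zeta^n)^p]\to E_\tau[\zeta^p]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GK}]
Write $\xi=\xi^\tau$. We have seen that the limit exists and is at most
$\gamma^{-1}$. By \eqref{eq:classbound} and \eqref{eq:qbound},
$1\le C\|\xi^q\|^2\le C'\mu(\tau)$, which is the lower bound.

Since $\xi-\be\in\cE$, we have
$\gamma\|\xi^p\|^2=\cB(\xi,\be)=E_\tau[\xi^p]=\mu(\tau)$. Suppose that
$\mu(\tau)=\gamma^{-1}$. Then $\xi^p\equiv\gamma^{-1}$, and the argument for
uniqueness gives $\xi^q\equiv-1$. Harmonicity now says that
$\sum_xE_\tau[\partial_{q_x}\varphi]=0$ for all $\varphi\in\cC$. So $\nu_\tau$ is
invariant under all real translations of the positions. Looking at the conditional
law of $q_0$, we see that $W$ is constant.

Finally let $\tau_k\to\tau$. The norms of the $\xi^{\tau_k}$ are bounded, so along a
subsequence the joint law of $\omega$ and of the components of $\xi^{\tau_k}$
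converges. In the limit, take the conditional expectation of the components given
$\omega$. This is a form in $L^2(\nu_\tau)^2$. Closedness, harmonicity and
\eqref{eq:class} are linear conditions, with bounded test functions that are
$\nu_\tau$-a.e.\ continuous, so they pass to the limit. The limit form is therefore
$\xi^\tau$, and $\mu(\tau_k)\to\mu(\tau)$.
\end{proof}

\section{Characterization of the limit points}\label{sec:limit}

Fix $T>0$. Choose $t$ uniformly in $[N^{-2},T]$, $x$ uniformly in the ring, and a
configuration $z$ with density $f=f_{N^2t}$. Let $\bP_N$ be the joint law of
\[
\varsigma=(t,x/N,\pi_t^N),\qquad\omega=S_xz,\qquad
\xi^N=\big(N\nabla_{x+y}\log f(z)\big)_{y\in\Z}.
\]
By \eqref{eq:apriori},
\begin{equation}\label{eq:L2}
\bE_N\big[r_0^2+p_0^2+|\xi_\alpha^N|^2\big]\le C\quad\text{for every }\alpha .
\end{equation}
Moreover $\bE_N\|\pi^N_t\|^2_{H^{-1}}\le C$. So $\bP_N$ is tight, if we regard
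$\pi_t^N$ as an element of $H^{-2}(\T)$.

Let $\bP$ be a limit point, and write $\varsigma=(t,u,\rho)$. The variable $u$ is
uniform and independent of $(t,\rho)$. The discrete Parseval identity gives
$\bE\|\rho\|_{L^2}^2\le C$. Let $\xi_\alpha(\varsigma,\omega)$ be the conditional
expectation, given $(\varsigma,\omega)$, of the limit of $\xi^N_\alpha$.

We use test functions $a(\varsigma)$ that vanish for $t$ near $0$ and $T$, and that
are smooth functions of $t$, $u$ and finitely many Fourier coefficients of $\rho$,
bounded together with their derivatives. As a function of the configuration, $a$
does not depend on the velocities, and $\partial_{q_y}a=O(N^{-2})$ uniformly in
$y$. Integration by parts gives, for $\varphi\in\cC$,
\begin{equation}\label{eq:ibp}
N\,\bE_N[a\,\partial_\alpha^*\varphi]=\bE_N[a\,\varphi\,\xi_\alpha^N]+O(N^{-1}).
\end{equation}
Since $f$ is smooth, the same formula applies to the right hand side of
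\eqref{eq:gauge}. The uniform integrability needed below follows from
\eqref{eq:L2}. Statements for almost every $\varsigma$ are obtained from countable
families of test functions.

\begin{lem}\label{lem:loceq}
Under $\bP$, the law of $\omega$ given $\varsigma$ is $\nu_{\bm\tau(\rho(u))}$.
\end{lem}

\begin{proof}
Replacing $x$ with $x+1$ changes $a$ by $O(N^{-1})$, so the conditional law is
translation invariant. By \eqref{eq:ibp}, $\bE[a\,\partial^*_\alpha\varphi]=0$. By
Appendix A the conditional law is a mixture of the $\nu_\tau$. Let $\tau(\omega)$
be the tension of the ergodic component of $\omega$. We have to show that
$R(\tau(\omega))=\rho(u)$.

Let $\psi$ be as in Lemma \ref{lem:gauge}, with $j=0$ or $j=1$, and let
$c_N(y)=\bE_N[\psi_0\psi_y]$. This function is even and bounded uniformly in $N$.
For $2\le y\le N/2$, $\psi_0$ does not depend on $q_y$ or $q_{y+1}$. So
\eqref{eq:gauge} and \eqref{eq:L2} give
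\[
|c_N(y+1)-c_N(y)|\le C/N .
\]
Denote by a bar the average of the translates by $1,\dots,\ell$. Expanding the
square we find, for $\ell\le\delta N$, $|y|\le\delta N$ and $\delta<\frac14$,
\begin{equation}\label{eq:twoblocks}
\bE_N\big[(\bar\psi-\bar\psi\circ S_y)^2\big]\le C(\ell^{-1}+\delta).
\end{equation}

As $N\to\infty$ and then $\ell\to\infty$, the two averages $\bar\psi$ and the
average $\bar r$ converge jointly in law to $m_0(\tau)$, $m_1(\tau)$ and $R(\tau)$,
with $\tau=\tau(\omega)$. By \eqref{eq:m},
\begin{equation}\label{eq:taum}
\tau=\log\frac{m_1(\tau)}{m_0(\tau)}+V(1)-V(0),
\end{equation}
so $R(\tau)$ is a continuous function of $(m_0,m_1)\in(0,\infty)^2$. Therefore
\eqref{eq:twoblocks} implies that $\bar r-\bar r\circ S_y\to0$ in probability,
uniformly in $|y|\le\delta N$, as $N\to\infty$, $\ell\to\infty$ and $\delta\to0$ in
this order. By \eqref{eq:L2} the convergence holds in $L^1$.

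Average over $y$ with a smooth mollifier $\iota_\delta(y/N)$ supported in
$|y|\leq\delta N$. We obtain
$\bE|R(\tau(\omega))-\rho*\iota_\delta(u)|\to0$ as $\delta\to0$.
\end{proof}

From now on $\tau=\bm\tau(\rho(u))$.

\begin{lem}\label{lem:harm}
For almost every $\varsigma$, the $\xi_\alpha(\varsigma,\cdot)$ are the components
of a harmonic form in $L^2(\nu_\tau)^2$.
\end{lem}

\begin{proof}
Replacing $x$ with $x+y$ shows that the components at $y$ are the translates of
those at $0$. They are square integrable by \eqref{eq:L2}.

For $\varphi$ as in \eqref{eq:closed} we integrate by parts in $\alpha$ and
$\alpha'$. The second derivatives of $f$ cancel, and
\[
\bE_N\big[a(\xi^N_\alpha\partial^*_{\alpha'}\varphi
-\xi^N_{\alpha'}\partial^*_\alpha\varphi)\big]
=\bE_N\big[\varphi(\xi^N_\alpha\partial_{\alpha'}a
-\xi^N_{\alpha'}\partial_\alpha a)\big]=O(N^{-2}).
\]
So the limit form is closed.

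For $\varphi\in\cC$, It\^o's formula gives
$\bE_N[\varphi\,\partial_ta+N^2L(a\varphi)]=0$. By \eqref{eq:gen},
\[
\sum_y\bE_N\big[\xi^N_{p_y}\partial_{q_y}(a\varphi)
-(\xi^N_{q_y}+\gamma\xi^N_{p_y})\,a\,\partial_{p_y}\varphi\big]
=N\,\bE_N[L(a\varphi)]=O(N^{-1}).
\]
The $N$ terms that contain $\partial_{q_y}a$ add up to $O(N^{-1})$. The remaining
terms are finite in number, and their sum converges to
$-\bE[a\,\cB(\xi,d\varphi)]$. So the form is harmonic.
\end{proof}

Let $c(\varsigma)$ be the class of this form. It is measurable by
\eqref{eq:class}, and $\bE[c^2]\le C$ by \eqref{eq:classbound}.

\begin{lem}\label{lem:grad}
For almost every $(t,\rho)$, the function $u\mapsto\bm\tau(\rho(u))$ belongs to
$H^1(\T)$, and its derivative is $c$.
\end{lem}

\begin{proof}
We compute the limit of $N\,\bE_N[a(\psi_1-\psi_0)]$ in two ways. The
discontinuities of $\psi,b,\beta$ are $\bP$-negligible by Lemma \ref{lem:loceq}.
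Summation by parts gives $-\bE[m_j(\tau)\,\partial_ua]$. On the other hand,
\eqref{eq:gauge} and \eqref{eq:ibp} give $\bE[a\,\xi_{q_0}b]$, because the two
terms containing $\beta$ cancel by translation invariance. By \eqref{eq:class},
for almost every $(t,\rho)$,
\begin{equation}\label{eq:dm}
\partial_u\,m_j(\tau)=m_j'(\tau)\,c\quad\text{in the sense of distributions,}
\end{equation}
and the right hand side is in $L^2(\T)$.

So $u\mapsto(m_0(\tau),m_1(\tau))$ has an absolutely continuous version. Its values
lie in the closure of the curve $\{(m_0(s),m_1(s)):s\in\R\}$, which consists of the
curve and the origin. Let $O$ be the open set, of full measure, where this version
is not zero. By \eqref{eq:taum}, \eqref{eq:dm} and \eqref{eq:m}, $\tau$ is locally
absolutely continuous on $O$, with $\partial_u\tau=c$. Since $c\in L^2(\T)$, $\tau$
is bounded on each component of $O$. A component can therefore have no endpoint,
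and $O=\T$.
\end{proof}

By \eqref{eq:ohm} and the last two lemmas, the macroscopic velocity is
\begin{equation}\label{eq:velocity}
\bE[\xi_{p_0}\mid\varsigma]=\mu(\tau)\,\partial_u\tau=\partial_u\Phi(\rho(u)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:loc}]
Let $A(\rho)=A(\langle\rho,G_1\rangle,\dots,\langle\rho,G_k\rangle)$, where the
$G_i$ are trigonometric polynomials and $A$ is smooth and bounded together with its
derivatives. Set $DA(\rho,u)=\sum_i\partial_iA\,G_i(u)$. Then
\[
N^2LA=-\sum_xp_x\,N\Big(DA\big(\pi^N,\tfrac{x+1}N\big)
-DA\big(\pi^N,\tfrac xN\big)\Big).
\]
The interval $[0,N^{-2}]$ contributes $O(N^{-1})$ to $\mathbb EA(\pi_t^N)$. For
later times we integrate by parts in $p_x$. This gives, for $s\le T$,
\[
\mathbb EA(\pi_s^N)-\mathbb EA(\pi^N_0)
=-T\,\bE_N\big[\mathbf 1_{t\le s}\,\xi^N_{p_0}\,\partial_uDA\big]+o(1).
\]
By \eqref{eq:L2}, these functions of $s$ are equicontinuous up to $o(1)$. So, along
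a further subsequence, the law of $\pi_s^N$ converges for every $s$ to a measure
$Q_s$. We have $Q_0=\delta_{\rho_0}$ and $\sup_sQ_s[\|\rho\|^2_{L^2}]\le C$, and the
law of $(t,\rho)$ under $\bP$ is $T^{-1}dt\,Q_t(d\rho)$. By \eqref{eq:velocity},
\begin{equation}\label{eq:liouville}
Q_s[A]-A(\rho_0)=\int_0^sQ_t\Big[\int_\T\Phi(\rho(u))\,
\partial_u^2DA(\rho,u)\,du\Big]dt .
\end{equation}

By Appendix D, $Q_t=\delta_{\rho_t}$, where $\rho_t$ is the unique weak solution.
So the whole sequence converges. The moment bound in \eqref{eq:apriori} gives
convergence in $L^1$ and extends it to continuous $G$.

For the corollary, Lemma \ref{lem:loceq} now shows that the law of $(t,u,\omega)$
converges to $T^{-1}dt\,du\,\nu_{\bm\tau(\rho_t(u))}$. Replace $\varphi$ with its
average over $\ell$ translates, let $N\to\infty$, and apply the ergodic theorem as
$\ell\to\infty$.
\end{proof}

\section{Appendix A: Translation invariant Gibbs measures}

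Let $A_y:\Omega\to\Omega$ add $1$ to $r_y$, leaving the phases, the velocities and
the other increments unchanged.

\begin{prop}
Let $P$ be a translation invariant probability on $\Omega$ such that $r_0$ and
$p_0$ are integrable, and $E[\partial_\alpha^*\varphi]=0$ for all $\alpha$ and all
$\varphi\in\cC$. Then $P$ is a mixture of the measures $\nu_\tau$.
\end{prop}

\begin{proof}
The assumption says that the conditional law of finitely many particles, given the
others, is proportional to $e^{-\cH}$. Up to null sets, translation invariant events
do not depend on any finite set of particles. So the ergodic components of $P$ have
the same conditional laws, and we may assume that $P$ is ergodic.

Let $g(r)=e^{V(r)-V(r-1)}$. Let $F$ be a bounded local function such that $Fg(r_y)$
is bounded. Let $h\ge0$ be continuous, compactly supported and not zero. For $y'$
large, the change of variables that adds $1$ to $q_y,\dots,q_{y'-1}$ gives
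\[
E\big[F\,g(r_y)\,h(r_{y'})\big]
=E\big[(F\circ A_y)\,g(r_{y'})\,h(r_{y'}-1)\big].
\]
Average over $y'$ and use the ergodic theorem. We get
\[
E[F\,g(r_y)]=e^\tau E[F\circ A_y],\qquad
e^\tau:=E[g(r_0)h(r_0-1)]\,/\,E[h(r_0)] .
\]
This identity extends to all measurable $F\ge0$.

Now condition on $(z_x)_{x\le-k}$ and on $(z_x)_{x\ge k}$, each taken modulo $\Z$
separately. What remains random is $(z_x)_{|x|<k}$ and the integer part of
$q_k-q_{-k}$. The identity above determines the relative weights of the values of
this integer. So the conditional law is proportional to
$e^{-\cH+\tau(q_k-q_{-k})}$, as it is under $\nu_\tau$. Letting $k\to\infty$, the
uniform mixing of the phases gives $P=\nu_\tau$.
\end{proof}

\section{Appendix B: A variance inequality}

In this appendix and in the next one $\tau$ is fixed, and the constants may depend
on it. For $\ell\ge2$ let
\[
a_\ell(s)=e^{-|s|/\sqrt\ell}\Big/\sum_{k\in\Z}e^{-|s+k|/\sqrt\ell},
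\qquad\text{so that}\qquad|a_\ell'|\le2a_\ell/\sqrt\ell .
\]
Lift the law of $(z_1,\dots,z_\ell)$ under $\nu_\tau$ to a $\Z$-periodic measure on
$\R^{2\ell}$, and multiply it by $a_\ell(q_1)$. The result is a probability
$\hat\nu$, whose projection modulo $\Z$ is the original law. Under $\hat\nu$ the
positions still form the chain \eqref{eq:chain}.

\begin{prop}\label{prop:var}
For $F\in H^1(\hat\nu)$,
\[
\Var_{\hat\nu}(F)\le C\ell\,\Gamma^2,\qquad\text{where}\quad
\Gamma=\sum_{y=1}^\ell\|\nabla_yF\|_{L^2(\hat\nu)} .
\]
\end{prop}

\begin{proof}
We may take $F$ smooth with compact support. Let $\cF_y=\sigma(z_1,\dots,z_y)$,
$M_y=E[F|\cF_y]$ and $D=\max_{2\le y\le\ell}\|M_y-M_{y-1}\|$. Let $e_y$ be the unit
vector in the direction $q_y$.

\emph{Step 1: integer shifts.} Let $y\ge2$, and let $w$ be the density of
$z=(z_1,\dots,z_y)$. We claim that
\begin{equation}\label{eq:shift}
\int|M_y(z+e_y)-M_y(z)|^2\min\big(w(z),w(z+e_y)\big)\,dz\le C\Gamma^2 .
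\end{equation}
The chain commutes with integer translations. So $M_y(z+e_y)-M_y(z)$ is the
conditional mean of the change of $F$ when $q_y,\dots,q_\ell$ are all raised by $1$.
Raise them one at a time, from left to right, and consider the moment when $q_x$
has been raised by $s\in[0,1]$.

The first $y$ particles are then at $z'=z+se_y$ if $x=y$, and at $z'=z+e_y$ if
$x>y$. Compare the law of the other particles with their conditional law given
$z'$. Since $W$ is periodic, the density is at most
$\exp(C+C\sum|r_{x'}|)$, where the sum is over $x'\in\{x,x+1\}$ with
$y<x'\le\ell$. This has bounded conditional second moment. By the Schwarz
inequality, the mean of $\partial_{q_x}F$ at this moment is at most
$C\,E[|\partial_{q_x}F|^2|\cF_y]^{1/2}(z')$ in absolute value. By the convexity of
$V_0$ we have $\min(w(z),w(z+e_y))\le Cw(z')$. Minkowski's inequality now gives
\eqref{eq:shift}.

\emph{Step 2: a Poincar\'e inequality in fixed dimension.} Fix $k\ge1$. Let
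$x\ge2$ and $y=x+k\le\ell$, and condition on $\cF_{x-1}$ and $\theta_y$. Then
$(z_x,\dots,z_y)$ ranges over a copy of $\R^{2k+1}\times\Z$, the discrete
coordinate being $q_y$. Its weight $w$ is comparable, with constants depending on
$k$, to a multiple of $e^{-U}$, where $U$ is a function on $\R^{2k+2}$ with
$c_k\le\nabla^2U\le C$. We claim that for bounded smooth $g$
\begin{equation}\label{eq:mixed}
\Var_w(g)\le C_k\,\mathcal D,\qquad
\mathcal D=\int|\nabla'g|^2w
+\int|g(\cdot+e_y)-g|^2\min\big(w,w(\cdot+e_y)\big),
\end{equation}
where $\nabla'$ is the gradient in the continuous coordinates.

Given $B>0$, take a cube $K$ centered at the minimum of $U$, of size depending only
on $k$ and $B$, so large that outside $K$ some unit coordinate step decreases $U$
by at least $B$. Let $\mathcal T$ be such a step. This map is piecewise a
translation, and it is at most $(4k+4)$-to-one. By the convexity of $U$,
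$\|(g-g\circ\mathcal T)\mathbf 1_{K^c}\|^2\le C_k\mathcal D$. For $B$ large,
$\|(g\circ\mathcal T)\mathbf 1_{K^c}\|\le\frac12\|g\|$. Hence
$\|g\|^2\le C_k(\mathcal D+\|g\mathbf 1_K\|^2)$. On $K$ the weight is comparable to a
constant. So $\|g\mathbf 1_K\|^2\le C_k\mathcal D$ after subtracting a constant from
$g$, and \eqref{eq:mixed} follows.

\emph{Step 3: martingale increments.} We have $\nabla'M_y=E[\nabla'F|\cF_y]$. So
\eqref{eq:shift} and \eqref{eq:mixed} give
\[
\|M_y-X\|\le C_k\Gamma,\qquad X:=E[F|\cF_{x-1},\theta_y].
\]
The law of $\theta_y$ given $\cF_x$ has density $1+O(e^{-ck})$ with respect to its
law given $\cF_{x-1}$. Therefore
\[
\|E[X|\cF_x]-M_{x-1}\|\le Ce^{-ck}\|X-M_{x-1}\|\le Ce^{-ck}\sqrt{k+1}\,D .
\]
Fix $k$ so that the right hand side is at most $D/2$. Then
$\|M_x-M_{x-1}\|\le C\Gamma+D/2$. If $x+k>\ell$, the ordinary Poincar\'e inequality
in the variables $z_x,\dots,z_\ell$ gives $\|M_x-M_{x-1}\|\le C\Gamma$. We conclude
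that $D\le C\Gamma$.

The density of $q_1$ is comparable to $\ell^{-1/2}e^{-|s|/\sqrt\ell}$, so
$\Var(M_1)\le C\ell\|\nabla_1M_1\|^2$. Differentiating \eqref{eq:chain},
\[
\partial_{q_1}M_1=E[\partial_{q_1}F|\cF_1]+E[(M_2-M_1)V'(r_2)|\cF_1].
\]
So $\|\nabla_1M_1\|\le C\Gamma$, and $\Var(F)\le\Var(M_1)+\ell D^2\le C\ell\Gamma^2$.
\end{proof}

\section{Appendix C: Closed forms}

We prove Proposition \ref{prop:closed}. Let $\xi$ be a closed form with
$\|\xi\|\le1$. We write $z=(z_1,\dots,z_\ell)\in\R^{2\ell}$, and $E_\tau[\,\cdot\,|z]$
for the conditional expectation given these particles. Set
\[
m_0=\lfloor R(\tau)\ell\rfloor,\qquad\Theta(z)=(|q_1|+|q_\ell-m_0|)/\sqrt\ell .
\]
By mixing, $\|\Theta\|_{L^2(\hat\nu)}\le C$.

\subsection*{Step 1: storing length in kinks}
Sample $(z_x)_{x\le0}$ and $(z_x)_{x>\ell}$ independently from the marginals of
$\nu_\tau$, with $q_0\in[0,1)$ and $q_{\ell+1}\in m_0+[0,1)$. Divide
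$\{\ell+2,\ell+3,\dots\}$ into consecutive intervals $I_1,I_2,\dots$ with
\[
|I_i|=\big\lceil\sqrt\ell+i^2/\sqrt\ell\,\big\rceil,\qquad\text{so that}\qquad
\sum_i|I_i|^{-1}\le\pi/2 .
\]
Choose independent uniform points $Y_i\in I_i$. For $m\in\Z$, modify the right half
of the sample by
\[
q_x\longmapsto q_x+\sgn(m)\,\#\{i\le|m|:\ Y_i>x\},\qquad x>\ell .
\]
This moves $q_{\ell+1}$ by $m$, subtracts $\sgn m$ from
$r_{Y_1},\dots,r_{Y_{|m|}}$, and moves only finitely many particles. In the mirror
way, modify the left half so that $q_0$ moves by $k\in\Z$. Let $\omega^{k,m}(z)$ be
the configuration made of $z$ and the two modified halves. We denote by $\tilde E$
the average over the samples and the random points.

Suppose that
\begin{equation}\label{eq:near}
|q_1-k|\le2,\qquad|q_\ell-m_0-m|\le2 .
\end{equation}
We claim that the law of $\omega^{k,m}(z)$ has a density $X$ with respect to
$\nu_\tau(\cdot|z)$, and that $E_\tau[X^4|z]\le C$ uniformly in $\ell,k,m,z$.

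The laws of $q_0$ and $q_{\ell+1}$ contribute a bounded factor to $X$, by
\eqref{eq:near}. Subtracting $\epsilon=\sgn m$ from $r_y$ contributes the factor
$X_y=e^{V(r_y)-V(r_y+\epsilon)+\epsilon\tau}$. Given the phases, the $X_y$ are
independent, with mean one and bounded fourth moment. The kinks on the right
contribute $\prod_{i\le|m|}\big(|I_i|^{-1}\sum_{y\in I_i}X_y\big)$, whose fourth
moment is at most $\prod_i(1+C/|I_i|)\le C$. The left half is conditionally
independent of the right half and is treated in the same way. This proves the
claim. In particular, under \eqref{eq:near},
\begin{equation}\label{eq:glue}
\big|\tilde E\,F(\omega^{k,m}(z))\big|\le C\,E_\tau[F^2|z]^{1/2}
\qquad\text{for }F\in L^2(\nu_\tau).
\end{equation}

\subsection*{Step 2: a potential}
Since $\xi$ is closed, the vector field $\tilde E\,\xi_\alpha(\omega^{0,0}(z))$ on
$\R^{2\ell}$ is the weak gradient of a function $G_{0,0}$. Define $G_{k,m}-G_{0,0}$
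as the $\tilde E$-average of the line integral of $\xi$ from $\omega^{0,0}(z)$ to
$\omega^{k,m}(z)$, along a finite path of unit coordinate steps. By closedness the
integral is almost surely independent of the path, and
\[
\partial_\alpha G_{k,m}(z)=\tilde E\,\xi_\alpha(\omega^{k,m}(z)).
\]
All these averages are locally square integrable in $z$. Indeed \eqref{eq:glue} and
the estimate below hold also without \eqref{eq:near}, with constants that are
locally bounded in $z$ for fixed $k,m$.

Let $m\ge0$ and assume \eqref{eq:near}. To go from $\omega^{k,m}$ to
$\omega^{k,m+1}$, raise $q_{\ell+1},\dots,q_{Y_{m+1}-1}$ by $1$, one at a time. Let
$\mathcal T$ be the map that raises $q_{\ell+1},\dots,q_{x-1}$ by $1$ and $q_x$ by
$s\in[0,1]$. The law of $\mathcal T\omega^{k,m}(z)$ has a density with respect to
$\nu_\tau(\cdot|z)$ whose second moment is
\[
E_\tau\big[X^2e^{\cH\circ\mathcal T-\cH}\,\big|\,z\big]
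\le E_\tau\big[X^2e^{C(1+|r_{\ell+1}|+|r_x|+|r_{x+1}|)}\,\big|\,z\big]\le C .
\]
Moreover $Y_{m+1}-\ell\le L(z):=C\ell(1+\Theta(z))^3$. Hence
\begin{equation}\label{eq:increment}
|G_{k,m+1}(z)-G_{k,m}(z)|\le C\sum_{1\le y\le L(z)}
E_\tau\big[\xi_{q_{\ell+y}}^2\big|z\big]^{1/2}.
\end{equation}
The same bound holds for negative $m$, and its mirror image holds for the
increments in $k$.

Let $\sigma\ge0$ be smooth, supported in $(-1,1)$, with $\sum_k\sigma(\cdot-k)=1$.
For a large constant $K$, set
\[
G(z)=\sum_{k,m}\sigma(q_1-k)\,\sigma(q_\ell-m_0-m)\,G_{k,m}(z),\qquad
\chi=e^{-\Theta/K}.
\]
For $\alpha\ne q_1,q_\ell$, the derivative $\partial_\alpha G$ is a convex
combination of the $\partial_\alpha G_{k,m}$. So its norm in $L^2(\hat\nu)$ is
bounded, by \eqref{eq:glue}. The derivatives in $q_1$ and $q_\ell$ contain in
addition the increments \eqref{eq:increment}. We have $\chi^2L\le C_K\ell$ and
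$\chi^2L^3\le C_K\ell^3$. By the Schwarz inequality, the squared norm of $\chi$
times the right hand side of \eqref{eq:increment} is at most
\[
C\sum_{y\ge1}\sup_z\big(\chi^2L\,\mathbf 1_{L\ge y}\big)
\le C_K\sum_{y\ge1}\ell\min(1,\ell^2/y^2)\le C_K\ell^2 .
\]
Altogether $\sum_y\|\chi\nabla_yG\|_{L^2(\hat\nu)}\le C_K\ell$.

\subsection*{Step 3: a local function}
Let $v=\chi(G-c_0)$, with the constant $c_0$ chosen so that $v$ has mean zero under
$\hat\nu$. The function $\chi$ depends only on $q_1$ and $q_\ell$, and its two
derivatives are bounded by $\chi/(K\sqrt\ell)$. Proposition \ref{prop:var} gives
\[
\|v\|\le C\sqrt\ell\,\Big(C_K\ell+\frac{2\|v\|}{K\sqrt\ell}\Big).
\]
For $K$ large it follows that $\|v\|\le C_K\ell^{3/2}$. To justify this, argue first
with $G$ truncated at the levels $\pm M$. The bound is uniform in $M$, so the
corresponding constants $c_0$ stay bounded, and Fatou's lemma applies.

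Define a local function on $\Omega$ by
\[
F(z)=\sum_{k\in\Z}a_\ell(q_1+k)\,v(z+k),
\]
where $k$ is added to all the positions. This is the conditional expectation of $v$
under $\hat\nu$, given $z$ modulo $\Z$. By Jensen's inequality, in $L^2(\nu_\tau)$,
\begin{equation}\label{eq:Fbounds}
\|\partial_{q_1}F\|+\|\partial_{q_\ell}F\|\le C_K\ell,\qquad
\|\partial_\alpha F\|\le C\quad\text{for }\alpha\ne q_1,q_\ell .
\end{equation}

Let $\eta$ be a pair of bounded local functions, with components $\eta_\alpha$
defined as for a form. If the site of $\alpha$ is far enough from the ends of
$[1,\ell]$, then $\eta_\alpha$ is a function of $z$. Apply \eqref{eq:glue} to
$\xi_\alpha-\eta_\alpha$ and use $1-\chi\le\Theta/K$. This gives
\[
\|\partial_\alpha F-\xi_\alpha\|\le C\|\xi-\eta\|+C\|\eta\|_\infty/K .
\]
Given $\ve>0$, choose $\eta$ and then $K$ so that the right hand side is at most
$\ve$. Then
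\begin{equation}\label{eq:approx}
\limsup_{\ell\to\infty}\big\|\ell^{-1}dF-\xi-(h^-_\ell+h^+_\ell,0)\big\|\le2\ve,
\end{equation}
where $h_\ell^-=\ell^{-1}(\partial_{q_1}F)\circ S_{-1}$ and
$h_\ell^+=\ell^{-1}(\partial_{q_\ell}F)\circ S_{-\ell}$.

\subsection*{Step 4: the boundary terms}
By \eqref{eq:Fbounds}, along a subsequence $h^\pm_\ell$ converge weakly to some
$h^\pm$. The function $h^+$ depends only on $(z_x)_{x\le0}$. Fix $\alpha\ne q_0$ and
take $\varphi$ as in \eqref{eq:closed}. By \eqref{eq:Fbounds},
\[
E_\tau[h_\ell^+\,\partial_\alpha^*\varphi]
=\ell^{-1}E_\tau\big[\partial_\alpha(F\circ S_{-\ell})\,
\partial_{q_0}^*\varphi\big]\longrightarrow0 .
\]
So $h^+$ is invariant under changes of finitely many coordinates other than $q_0$.

In particular $h^+\circ A_y=h^+\circ A_{y'}$ almost surely for $y'<y\le0$, with
$A_y$ as in Appendix A. As $y'\to-\infty$ we have $h^+\circ A_{y'}\to h^+$ in $L^1$.
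Indeed this is clear for local functions, and the image of $\nu_\tau$ under $A_{y'}$
has a density bounded in $L^2$. Hence $h^+\circ A_y=h^+$ for all $y\leq0$.

It follows that, for every $k$, $h^+$ is a function of $\theta_0$ and of
$(z_x)_{x\le-k}$ modulo $\Z$. By mixing, the conditional expectation of a local
function of $(z_x)_{x\le0}$ given these variables converges, as $k\to\infty$, to its
conditional expectation given $\theta_0$. So $h^+$ is a function of $\theta_0$. The
same is true of $h^-$.

A function in $L^2(\T)$ is a constant plus the derivative of a function in
$H^1(\T)$. Thus $(h^-+h^+,0)\in\R\be+\cE$. This space is closed, hence weakly closed,
and it contains $dF$. By \eqref{eq:approx}, the distance of $\xi$ from it is at most
$2\ve$. Since $\ve$ is arbitrary, Proposition \ref{prop:closed} is proved.\qed

\section{Appendix D: Uniqueness}

We use the monotonicity of $\Phi$ in the $H^{-1}$ norm, as in \cite{FS}.

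\begin{prop}
Let $(Q_t)_{t\le T}$ satisfy \eqref{eq:liouville} and
$\sup_tQ_t[\|\rho\|_{L^2}^2]<\infty$. Then $Q_t=\delta_{\rho_t}$, where $\rho_t$ is a
weak solution of \eqref{eq:hydro}. The weak solution is unique.
\end{prop}

\begin{proof}
Since $\Phi$ has at most linear growth, \eqref{eq:liouville} extends by truncation to
polynomials $A$ of degree at most two. Let $X_k$ and $Y_k$ be the Fourier
coefficients of $\rho$ and $\Phi(\rho)$. Then $X_0$ is deterministic, and
\[
\Var_{Q_s}(X_k)=-2(2\pi k)^2\int_0^s\operatorname{Re}\Cov_{Q_t}(X_k,Y_k)\,dt .
\]
By Parseval's identity,
\[
\sum_{k\ne0}\frac{\Var_{Q_s}(X_k)}{(2\pi k)^2}
=-2\int_0^s\!\!\int_\T\Cov_{Q_t}\big(\rho(u),\Phi(\rho(u))\big)\,du\,dt\le0,
\]
because $\Phi$ is increasing. So each $Q_s$ is a Dirac mass, and
\eqref{eq:liouville} with linear $A$ is the weak form of \eqref{eq:hydro}. If
$\rho_t$ and $\rho_t'$ are two weak solutions with the same initial value, we apply
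this to $Q_t=\frac12(\delta_{\rho_t}+\delta_{\rho_t'})$ and obtain $\rho_t=\rho'_t$.
\end{proof}

\end{document}
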